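\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Generic nonlinear Schr\"odinger equations]{Periodic solutions of generic\\ nonlinear Schr\"odinger equations\\ and the ergodic hypothesis}
\author{Claude}
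\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonlinear Schr\"odinger equation on the circle with a $C^\infty$-generic regularizing nonlinearity has the following properties. Its smooth time-periodic solutions are dense, a generic smooth solution is dense in its component of the energy surface and has unbounded Sobolev norms, and its Gibbs measure is ergodic, even weakly mixing. In finite dimensions the last property is not generic, by KAM theory. For the proof we turn some of the infinitely many high Fourier modes into an energy reservoir and a clock with a very long period.
\end{abstract}

\maketitle
\tableofcontents

\section{Hamiltonian partial differential equations and three classical questions}

Nonlinear Schr\"odinger equations are the basic mean-field models for interacting bosons and for nonlinear waves. They are Hamiltonian systems with infinitely many degrees of freedom, so one would like to know how much of classical mechanics they inherit. For nonlinearities with a smoothing property this was studied by Kuksin \cite{K} in the case of Gromov's non-squeezing theorem, and by Fabert \cite{F} in the case of the Arnold conjecture on periodic orbits.

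In this paper we consider equations of the same kind and ask three older questions about a typical Hamiltonian. Are the periodic orbits dense, as Poincar\'e expected? Do single orbits fill the energy surface, as the quasi-ergodic hypothesis asserts? Do time averages agree with statistical averages, as in Boltzmann's ergodic hypothesis? For smooth Hamiltonians with finitely many degrees of freedom, KAM tori give a negative answer to the third question, and the first two are largely open. We show that in our infinite-dimensional setting all three answers are positive.

Let $\IH=L^2(S^1,\IC)$ with $S^1=\IR/2\pi\IZ$. We write $u=\sum_{j\in\IZ}z_j\be_j$ with $\be_j(x)=(2\pi)^{-1/2}e^{ijx}$, and we set
$$|u|_s^2=\sum_j(1+j^2)^s|z_j|^2,\qquad |u|=|u|_0.$$
The corresponding Sobolev spaces are $\IH_s$, and $\IH_\infty=C^\infty(S^1,\IC)$ carries its Fr\'echet topology. By $\pi_N$ we denote the projection onto $\IC^{2N+1}=\{z_j=0\text{ for }|j|>N\}$. A real function $F$ defines the Hamiltonian
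$$H(u)=H^0(u)+F(u),\qquad H^0(u)=\int_{S^1}|u_x|^2\,dx=\sum_j j^2|z_j|^2,$$
and the equations $i\dot z_j=\del H/\del\bar z_j$, that is,
\begin{equation}\label{nls}
i\del_tu=-\Delta u+\nabla F(u),\qquad (\nabla F)_j=\del F/\del\bar z_j.
\end{equation}
In the coordinates $z_j=\sqrt{I_j}\,e^{-i\theta_j}$ they read $\dot\theta_j=\del H/\del I_j$ and $\dot I_j=-\del H/\del\theta_j$.

We call $F$ \emph{invariant} if $F(e^{i\theta}u)=F(u)$ for all $\theta$. In this case $|u|$ is conserved. As in \cite{F}, our phase space is the projective Hilbert space $\IP(\IH)=\IS/S^1$, where $\IS$ is the unit sphere of $\IH$, and the smooth states form the Fr\'echet manifold $\IP(\IH_\infty)$. We identify subsets of these spaces with their preimages in $\IS$.

\section{Nonlinear Schr\"odinger equations with regularizing nonlinearity}

\begin{definition}
A \emph{regularizing nonlinearity} is a smooth invariant real function $F$ on the ball $\{u\in\IH:|u|<2\}$ such that for every integer $r\geq0$
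$$\|F\|_r:=\sup\big\{|d^kF(u)(v_1,\ldots,v_k)|:\ |u|<2,\ 0\leq k\leq r,\ |v_1|_{-r},\ldots,|v_k|_{-r}\leq1\big\}$$
is finite. With these norms the regularizing nonlinearities form a Fr\'echet space $\FF$. We call $F\in\FF$ \emph{finite-dimensional} if $F=F\circ\pi_N$ for some $N$.
\end{definition}

The space $\FF$ contains the time-independent nonlinearities of convolution type $F(u)=\int f(|u*\psi|^2,x)\,dx$ from \cite{K}, \cite{F}, where $f$ and $\psi$ are smooth, and all many-body interactions with smooth kernels; see \cite{FL} for related classes. It also contains every smooth invariant function of finitely many modes with bounded derivatives. For a fixed finite set of modes, $\|\cdot\|_r$ is equivalent to the $C^r$-norm.

\begin{lemma}\label{approx}
The finite-dimensional nonlinearities are dense in $\FF$.
\end{lemma}

\begin{proof}
We have $|v-\pi_Nv|_{-r-1}\leq N^{-1}|v|_{-r}$. Applying this to the arguments $v_1,\ldots,v_k$ and, by the mean value theorem, to the base point $u$, we get $\|F-F\circ\pi_N\|_r\leq C_rN^{-1}\|F\|_{r+1}$.
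\end{proof}

We next recall the Gibbs measure, see \cite{LRS}, \cite{Bo1}. Let $\gamma$ be the Gaussian measure under which the coordinates of $w=(z_j)_{j\neq0}$ are independent with densities $\pi^{-1}j^2\exp(-j^2|z_j|^2)$. Since $\sum j^{-2}<\infty$, it is a measure of full support on $\ell^2$. We condition $\gamma$ on $|w|<1$ and put $z_0=(1-|w|^2)^{1/2}e^{-i\theta_0}$ with an independent uniform angle $\theta_0$. This defines a probability measure $\mu_0$ on $\IS$. The \emph{Gibbs measure} is
$$\mu_F=Z_F^{-1}e^{-F}\mu_0,\qquad Z_F=\int e^{-F}d\mu_0 .$$
It descends to a measure of full support on $\IP(\IH)$. The surface measure of a sphere in $\IC^{2N+1}$ is a multiple of $d\theta_0$ times Lebesgue measure in the remaining coordinates. Hence, for $F=F\circ\pi_N$:
\begin{equation}\label{gibbs}
\parbox{0.82\textwidth}{\emph{Conditioned on $(z_j)_{|j|>N}$, the vector $z=\pi_Nu$ has density proportional to $e^{-H(z)}$ with respect to surface measure on the sphere $|z|^2=1-\sum_{|j|>N}|z_j|^2$.}}
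\end{equation}
We have set the temperature equal to one. Any other fixed inverse temperature $\beta$ amounts to replacing $j^2$ by $\beta j^2$ and rescaling $F$ and time, which affects none of the arguments.

\begin{proposition}\label{flow}
For $F\in\FF$, equation \eqref{nls} defines a global flow $\phi^F_t$ on $\IS$ and on $\IP(\IH)$ which preserves $\mu_F$. It maps smooth states to smooth states of the same energy. For fixed $t$, the map $(F,u)\mapsto\phi_t^F(u)$ is continuous, both for the topology of $\IH$ and for that of $\IH_\infty$.
\end{proposition}

\begin{proof}
The map $\nabla F$ is bounded and Lipschitz from the ball into every $\IH_s$. Existence, regularity and continuity therefore follow from Duhamel's formula, Gronwall's inequality and the conservation of $|u|$. If $F=F\circ\pi_N$, the flow is the product of a Hamiltonian flow on $\IC^{2N+1}$ and rotations of the other modes, so it preserves $\mu_F$ by \eqref{gibbs} and Liouville's theorem. The general case follows from lemma \ref{approx} and dominated convergence.
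\end{proof}

\section{Statement of the main theorem}

By a \emph{periodic orbit} we mean a non-constant periodic orbit in $\IP(\IH_\infty)$. It corresponds to a smooth solution of \eqref{nls} with $u(t+T)=e^{-i\mu}u(t)$ for some $T>0$ and $\mu\in\IR$, so that $|u(t,x)|$ is periodic in space and time. We denote by $\Sigma_E$ the set of points of $\IP(\IH_\infty)$ which have energy $E$ and are not stationary. Recall that a measure-preserving flow is \emph{weakly mixing} if its only eigenfunctions in $L^2$ are the constants.

\begin{theorem}\label{main}
There is a dense $G_\delta$-subset of $\FF$ such that every $F$ in it has the following properties.
\begin{itemize}
\item[i)] The periodic orbits are dense in $\IP(\IH_\infty)$.
\item[ii)] For all $u$ in a dense $G_\delta$-subset of $\IP(\IH_\infty)$, the forward orbit of $u$ is dense, in the $C^\infty$-topology, in the path component of $\Sigma_{H(u)}$ containing $u$. Moreover $\sup_{t>0}|\phi^F_t(u)|_s=\infty$ for every $s>1$.
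\item[iii)] The flow on $\IP(\IH)$ is weakly mixing, and in particular ergodic, with respect to $\mu_F$.
\end{itemize}
\end{theorem}

No smallness and no arithmetic condition is assumed. By iii) and Birkhoff's theorem,
$$\lim_{\tau\to\infty}\frac1\tau\int_0^\tau g(\phi^F_tu)\,dt=\int g\,d\mu_F$$
holds for $\mu_F$-almost every $u$ and all bounded continuous functions $g$ on $\IP(\IH)$. Almost every orbit is thus dense in $\IP(\IH)$, and all invariant tori together have Gibbs measure zero. There is no conflict with the conservation of energy, since $H=\infty$ almost surely.

\begin{remark}
We compare the theorem with earlier work.
\begin{itemize}
\item[i)] In finite dimensions, ergodicity is generic for measure-preserving homeomorphisms \cite{OU}, but not for smooth Hamiltonians \cite{MM}. Density of periodic orbits and existence of dense orbits are known to be generic for $C^1$-perturbations of the vector field or map \cite{PR}, \cite{ABC}. In the $C^\infty$-topology, the former is known for Hamiltonian diffeomorphisms of surfaces \cite{AI}, and both fail on certain symplectic tori; see \cite{He} for these examples and for the open problems.
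\item[ii)] For Hamiltonian PDE, periodic solutions have been constructed near equilibria \cite{CW}, \cite{BB}, by variational methods \cite{Ra}, and by Floer theory \cite{F}, \cite{FL}; see also \cite{Be}. Invariant tori, even of infinite dimension, are known near equilibria \cite{EK}, \cite{BGR}. We do not know of an earlier density result for a non-integrable equation.
\item[iii)] The existence of solutions with unbounded Sobolev norms is one of the problems in \cite{Bo3}. Examples are known for special equations, see \cite{Bo2}, \cite{Ha}, \cite{GG}. Here it holds for the generic solution of the generic equation.
\item[iv)] Invariant Gibbs measures go back to \cite{LRS}, \cite{Bo1}. McKean \cite{Mc} proved ergodicity for a wave equation on the whole line, where waves can escape to infinity. As far as we know, part iii) gives the first Hamiltonian PDE on a compact domain with an ergodic Gibbs measure.
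\item[v)] Genericity refers to the whole space $\FF$. Every time-independent equation of convolution type is therefore a limit of equations as in the theorem, but we make no claim about genericity within that smaller family, or about local nonlinearities such as $|u|^2u$. Unlike in \cite{F}, the periods in part i) are not prescribed. We do not use the results of \cite{F}.
\end{itemize}
\end{remark}

The idea of the proof is as follows. By lemma \ref{approx} we may start from a finite-dimensional nonlinearity, for which all high modes are free oscillators. Suppose that we could give the low modes an arbitrary sequence of kicks of size $\eps$. Then a number of kicks polynomial in $1/\eps$ would suffice to close an orbit, to connect two open sets, or to destroy a correlation. We let $D$ free oscillators choose the kicks. If their phases are read with precision $1/Q$, they form a clock with about $Q^D$ different positions, while the perturbation has size $\eps Q^r$ in the norm $\|\cdot\|_r$. Since we have infinitely many oscillators, we can take $D$ much larger than $r$. Two further oscillators supply and absorb the energy of the kicks.

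The clock is a variant of Herman's coupling lemma, presented in \cite{MS}, where a periodic orbit whose period is a product of primes triggers a kick in another factor. Skew products which simulate random kicks are also familiar from Arnold diffusion, see \cite{Mo}, \cite{NP}. The category argument for weak mixing goes back to \cite{Hal}, and obtaining ergodicity from approximation by periodic motions goes back to \cite{AK}.

In section 4 we study weak random kicks in finite dimensions, and in section 5 we relate the resulting equilibria to the Gibbs measure. Section 6 contains the construction of the clock and the reservoir. In section 7 we close orbits and solve the small divisor problem which arises when we make them persist. The proof is completed in section 8.

\section{Weak random kicks in finite dimensions}

Let $F=F\circ\pi_N$. We denote by $K$ the restriction of $H$ to $\IC^{2N+1}$ and by $\phi^K_t$ its flow, and we put
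$$S_m=\{z\in\IC^{2N+1}:|z|^2=m\},\qquad \Omega_E=\{z\in\IC^{2N+1}:|z|<1,\ K(z)<E\},$$
where $0<m<1$. If $h\in C_c^\infty(\Omega_E)$ is invariant, its Hamiltonian flow $\psi^h_s$ preserves $\Omega_E$, each sphere $S_m$ and its surface measure, and each connected component of $\Omega_E\cap S_m$. The same holds for $\phi^K_t$.

\begin{lemma}\label{constant}
For each $E$ there is a countable family $\mathcal H_E$ of invariant functions in $C_c^\infty(\Omega_E)$ with the following property. If $f\in L^2(\Omega_E\cap S_m)$ is preserved by $\psi^h_s$ for all $h\in\mathcal H_E$ and all rational $s$, then $f$ is almost everywhere constant on each component of $\Omega_E\cap S_m$.
\end{lemma}

\begin{proof}
Take the functions $\chi(z)\langle Az,z\rangle$, where $A$ runs through a basis of the Hermitian matrices and $\chi$ through a sequence of invariant cut-off functions exhausting $\Omega_E$. Where $\chi\equiv1$, their Hamiltonian vector fields are $-iAz$, and these span the tangent space of the sphere. So all distributional derivatives of $f$ vanish.
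\end{proof}

The next lemma says that about $\eps^{-2}$ random kicks of size $\eps$ are enough, whatever the motion between the kicks may be.

\begin{lemma}\label{random}
Let $(V^j_s)_{s\in\IR}$, $j\geq1$, be strongly continuous unitary groups on a Hilbert space, let $V^0_s=1$, and let $\Pi$ be the orthogonal projection onto the common fixed space. For every vector $g$ and every $\eta>0$ there are $L$, $C$ and $\eps_0>0$ with the following property. For every $0<\eps<\eps_0$, every unitary operator $U$ and every $f$ with $\|f\|\leq1$, there is an integer $1\leq k\leq C\eps^{-2}$ with
$$|\langle P^k(g-\Pi g),f\rangle|\leq\eta,\qquad\text{where}\quad P=\frac1{L+1}\sum_{j=0}^LV^j_\eps U.$$
\end{lemma}

\begin{proof}
The orthogonal complement of the common fixed space is the closed span of the ranges of the generators. Hence there are $L$ and vectors $g_1,\ldots,g_L$ in the domains of the generators such that, for all small $\eps$,
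$$\Big\|g-\Pi g-\eps^{-1}\sum_{j=1}^L(V^j_\eps-1)g_j\Big\|\leq\eta/2 .$$
Put $f_k=(P^*)^kf$. Then $f_{k+1}$ has the same norm as the mean of the vectors $V^j_{-\eps}f_k$, $0\leq j\leq L$, each of which has norm $\|f_k\|$. Therefore
$$\|f_k\|^2-\|f_{k+1}\|^2=\frac1{(L+1)^2}\sum_{j<j'}\|V^j_{-\eps}f_k-V^{j'}_{-\eps}f_k\|^2\geq\frac1{(L+1)^2}\sum_{j=1}^L\|(V^j_{-\eps}-1)f_k\|^2 .$$
The left-hand sides have sum at most one. So for every integer $\tau\geq 1$ there is $1\leq k\leq\tau$ for which the right-hand side is at most $1/\tau$. For this $k$,
$$|\langle g-\Pi g,f_k\rangle|\leq\frac\eta2+\frac{L+1}{\eps\sqrt\tau}\Big(\sum_j\|g_j\|^2\Big)^{1/2}.$$
It remains to take $\tau=\lfloor C\eps^{-2}\rfloor$ with $C$ large.
\end{proof}

Our kicks will depend on the total energy $E$ which the low modes share with a reservoir.

\begin{definition}
A \emph{system of windows} is a finite family of disjoint bounded intervals $(E_p,E_p')$ together with compact sets $J_p\subset(E_p,E'_p)$. A \emph{control} is a tuple $h=(h_p)$ of invariant functions $h_p\in C_c^\infty(\Omega_{E_p})$. It acts on pairs $(z,E)$ by
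$$\psi^h_s(z,E)=(\psi^{h_p}_s(z),E)\quad\text{if }E\in J_p,$$
and trivially if $E\notin\bigcup J_p$. A control is \emph{basic} if one component $h_p$ lies in $\mathcal H_{E_p}$ and the others vanish. The flow $\phi^K_t$ acts on $(z,E)$ through the first entry.
\end{definition}

\section{From finite to infinite dimensions}

In this section we fix $F=F\circ\pi_n$ and put $M=\sup|F|$. We also fix a continuous invariant function $g$ on the closed unit ball of $\IC^{2n+1}$ with $|g|\leq1$ and $\int g\,d\mu_F=0$. Here and below $g$ is identified with $g\circ\pi_n$.

For $N>n$ let $\nu=\nu_N$ be the law of the pair
$$(z,E)=(\pi_Nu,\ K(\pi_Nu)+X),$$
where $u$ has law $\mu_F$ and $X$ is an independent exponential variable with mean one. By \eqref{gibbs}, conditioned on $|z|^2=m$ and on $E$, the vector $z$ is uniformly distributed on $\Omega_E\cap S_m$. Hence $\nu$ is preserved by $\phi^K_t$ and by all controls. We first prove a version of the equivalence of ensembles.

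\begin{lemma}\label{ensembles}
As $N\to\infty$ we have $\int g(z)f(|z|^2,E)\,d\nu_N\to0$, uniformly over all measurable functions $f$ with $|f|\leq1$.
\end{lemma}

\begin{proof}
We regard $g$ and $F$ as functions of $w$, extended by zero to $|w|\geq1$, and write $\IE$ for the expectation over $w\sim\gamma$ and $X$. The variables $X_j=j^2|z_j|^2$, $j\neq0$, are then independent and exponential with mean one. Put $R=\sum_{|j|>N}|z_j|^2$ and $G=g\,d\mu_F/d\gamma$. The function $G$ is bounded, has mean zero and does not depend on $N$. Our integral is
$$\IE\Big[G\cdot f\Big(1-R,\ F+\sum_{0<|j|\leq N}X_j+X\Big)\Big].$$
Let $G'$ and $F'$ be the conditional expectations of $G$ and $F$ given $(z_j)_{0<|j|\leq l}$. A shift by $y$ changes the density of $X$ by at most $2|y|$ in $L^1$. Replacing $G,F$ by $G',F'$ therefore causes an error of at most
$$\IE|G-G'|+2\|G\|_\infty\IE|F-F'|,$$
which is arbitrarily small for large $l$, independently of $N$.

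Fix $l$, let $N>l$, and put
$$Y=F'+\sum_{0<|j|\leq l}X_j,\qquad \Gamma=X+\sum_{l<|j|\leq N}X_j.$$
The variables $(G',Y)$, $\Gamma$ and $R$ are independent, so $\IE[G'f(1-R,\Gamma)]=0$. The Gamma density of $\Gamma$ is unimodal, and its maximum $d_N$ tends to zero. A shift by $y$ changes it by at most $2d_N|y|$ in $L^1$. Hence $|\IE[G'f(1-R,Y+\Gamma)]|\leq2d_N\|G\|_\infty\IE|Y|\to0$.
\end{proof}

\begin{proposition}\label{equilibrium}
For every $\eta\in(0,1)$ there are $N$ and a system of windows such that $\nu(E\notin\bigcup J_p)\leq\eta$ and $\|\Pi g\|_{L^2(\nu)}\leq3\eta$. Here $\Pi$ is the projection onto the functions preserved by the flows of all basic controls.
\end{proposition}

\begin{proof}
Call $z\in\IC^{2N+1}$ \emph{hot} if
$$\sum_{n<|j|\leq N}\big(j^2-(n+1)^2\big)|z_j|^2>2M.$$
This sum tends to infinity $\gamma$-almost surely as $N\to\infty$.

We claim that all hot points of any set $\Omega_E\cap S_m$ lie in a single component. Starting from a hot point, keep $z_j$ fixed for $|j|\leq n$ and move the actions $|z_j|^2$, $n<|j|\leq N$, linearly into the mode $n+1$. This leaves $F$ unchanged and lowers $H^0$ monotonically by more than $2M$. Since initially $H^0<E+M$, the path ends in $\{H^0<E-M\}\cap S_m$. This set is contained in $\Omega_E$. It is connected, being the image of a convex set of actions times a torus of angles. This proves the claim.

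Choose $N$ so that the integrals in lemma \ref{ensembles} are at most $\eta^2$ in modulus and $z$ is hot with probability at least $1-\eta^2$. The law of $E$ has no atoms, so we can choose windows of length $\eta^2$ with $\nu(E\notin\bigcup J_p)\leq\eta^2$. Let $\mathcal G$ be the set where $z$ is hot and, for some $p$, we have $E\in J_p$ and $K(z)<E_p$. If $E\in J_p$ and $E-K(z)=X>\eta^2$, then $K(z)<E_p$. Hence $\nu(\mathcal G)\geq1-3\eta^2$.

The projection $\Pi$ is a conditional expectation, so $|\Pi g|\leq1$. Apply lemma \ref{constant} for almost every value of $(|z|^2,E)$. Together with the claim, it shows that on $\mathcal G$ the function $\Pi g$ agrees almost everywhere with a function $f(|z|^2,E)$, where $|f|\leq1$. Therefore $\|\Pi g\|^2=\langle g,\Pi g\rangle\leq\eta^2+2\cdot3\eta^2$.
\end{proof}

\section{High modes as clock and reservoir}

We now show that long sequences of kicks can be produced by a small \emph{time-independent} perturbation. We fix the following data:
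\begin{itemize}
\item a nonlinearity $F=F\circ\pi_N$, with $M=\sup|F|$, and a system of windows;
\item a bounded subset $\mathcal K$ of a finite-dimensional vector space of controls;
\item integers $r,D\geq1$ and numbers $\kappa\in(0,1/4)$ and $\rho>0$;
\item the index $a=N+1$, and an index $b>a+D$ so large that
\begin{equation}\label{large}
\omega\rho\geq M+\max_pE_p',\qquad\text{where }\omega=b^2-a^2 .
\end{equation}
\end{itemize}
The modes $a$ and $b$ form the reservoir, and the modes $a+1,\ldots,a+D$ form the clock. We put $T=2\pi/\omega$ and introduce the invariant quantities
$$E=K(z)+\omega I_b,\qquad\vartheta=\theta_b-\theta_a,\qquad\vartheta_l=\theta_{a+l}-\theta_a\quad(1\leq l\leq D),$$
where $z=\pi_Nu$. The angle $\vartheta$ is always represented in $(\kappa-2\pi,\kappa]$.

The only free parameter is a large integer $Q$, and we set
$$\eps=Q^{-r-1}.$$
By Bertrand's postulate there are distinct primes $q_1,\ldots,q_D$ in $[Q,2^DQ]$. Let $q=q_1\cdots q_D\geq Q^D$. Choose $\alpha_l\in q_l^{-1}\IZ\setminus\IZ$ such that
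$$\sigma_l:=\alpha_l\omega-\big((a+l)^2-a^2\big)\quad\text{satisfies}\quad|\sigma_l|\leq\omega/Q .$$
The \emph{reading} of the clock is the point $y\in\IR^D/\IZ^D$ with $y_l=(\vartheta_l-\alpha_l\vartheta)/2\pi$. We divide this torus into the $q$ \emph{cells} $c=\prod_l[c_l/q_l,(c_l+1)/q_l)$ with $c_l\in\IZ/q_l\IZ$. The \emph{core} of $c$ is the set where $q_ly_l-c_l\in[\kappa,1-\kappa]$ for all $l$. By the Chinese remainder theorem, translation by $\alpha=(\alpha_l)$ permutes the cells, and also their cores, in a single cycle of length $q$.

A \emph{program} is a map $\xi$ from the set of cells to $\mathcal K$. For a control $h$ we put $\Psi_h=\phi^K_T\circ\psi^h_\eps$. A state $u\in\IS$ is \emph{admissible} if
$$I_b>0,\quad I_a+I_b\geq2\rho,\quad I_{a+1},\ldots,I_{a+D}\geq\rho,\quad E\in\bigcup J_p,\quad\vartheta\leq0,$$
and if $y$ lies in the core of a cell.

\begin{proposition}\label{clock}
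There is a constant $C$, depending only on the fixed data, such that the following holds for all large $Q$. For every program $\xi$ there is a finite-dimensional $W\in\FF$ with $\|W\|_r\leq C/Q$ and with the following property. Let $u$ be admissible with reading in the cell $c$, and put $t_0=-\vartheta/\omega\in[0,T)$. Then under the flow of $F+W$ the value of $(z,E)$ at time $kT$ is
\begin{equation}\label{run}
\phi^K_{-t_0}\circ\Psi_{\xi(c+(k-1)\alpha)}\circ\cdots\circ\Psi_{\xi(c+\alpha)}\circ\Psi_{\xi(c)}\circ\phi^K_{t_0}(z,E)
\end{equation}
for every $k\geq1$. Along this orbit, $I_a+I_b$ and $I_{a+1},\ldots,I_{a+D}$ are constant, and $\dot\theta_a=a^2$, $\dot\vartheta=\omega$, $\dot\vartheta_l=\alpha_l\omega$. All other modes with $|j|>N$ move freely.
\end{proposition}

\begin{proof}
We choose smooth functions as follows.
\begin{itemize}
\item The derivative $\varphi'$ has compact support in $(0,\kappa)$, and $\varphi(0)=0$, $\varphi(\kappa)=1$.
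\item The function $\chi_p$ has compact support in $(E_p,E_p')$ and equals one near $J_p$.
\item The function $\zeta$ vanishes near $0$ and equals one on $[\rho/2,\infty)$.
\item The function $\varrho$ has compact support in $(0,1)$ and equals one near $[\kappa,1-\kappa]$.
\end{itemize}
For a cell $c$ let $\varrho_c(y)=\prod_l\varrho(q_ly_l-c_l)$ on $c$ and $\varrho_c=0$ elsewhere. Define
$$W=\sum_{l=1}^D\sigma_lI_{a+l}+\eps\,\omega\,\varphi'(\vartheta)\prod_{l=0}^D\zeta(I_{a+l})\sum_{c,p}\varrho_c(y)\,\chi_p(E)\,\xi(c)_p\big(\phi^K_{-\vartheta/\omega}(z)\big).$$

This function is invariant. On the support of the second term, the actions $I_a,\ldots,I_{a+D}$ are bounded away from zero. So is $I_b$, because there $E>E_p$, while $K(z)$ is at most the maximum of $K$ on the supports of the $p$-th components of the controls, which is less than $E_p$. Thus all the angles which occur are smooth functions there. The numbers $\alpha_l$ are bounded, and the $\varrho_c$ have disjoint supports and $C^r$-norms $O(Q^r)$. The set of modes involved does not depend on $Q$. Hence $\|W\|_r=O(Q^{-1}+\eps Q^r)=O(1/Q)$.

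Now let $u$ be admissible with $E\in J_p$. Consider the open set where the factors $\zeta$, $\varrho_c$ and $\chi_p$ are identically one, for some cell $c$. There the full Hamiltonian equals
\begin{equation}\label{reduced}
K(z)+\omega I_b+\eps\omega\varphi'(\vartheta)\,h\big(\phi^K_{-\vartheta/\omega}(z)\big)+a^2(I_a+I_b)+\sum_l(a^2+\alpha_l\omega)I_{a+l}
\end{equation}
plus the free Hamiltonian of the remaining modes, where $h=\xi(c)_p$. The same formula holds whenever $\vartheta$ lies outside the support of $\varphi'$.

The third term of \eqref{reduced} depends only on $z$ and $\vartheta$. So \eqref{reduced} yields the asserted frequencies and conserved actions. In particular $y$ is constant, except that it jumps by $\alpha$ when $\vartheta$ passes through $\kappa$. It therefore runs through the cores of $c,c+\alpha,c+2\alpha,\ldots$. Counting time from a moment when $\vartheta=0$, the equation for $z$ has the solution
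$$z(t)=\phi^K_t\circ\psi^h_{\eps\varphi(\omega t)}(z(0)),\qquad0\leq t\leq T .$$
The sum of the first three terms of \eqref{reduced} is conserved. Hence $E$ stays within $O(\eps)$ of its initial value and returns to it exactly after each passage through the support of $\varphi'$.

It remains to check that the orbit stays in the region where \eqref{reduced} is valid. For large $Q$ the energy $E$ stays in the interior of $\{\chi_p=1\}$. From $K\geq-M$ and \eqref{large} we get $I_b\leq\rho$, so $I_a\geq\rho$. Finally, $I_b$ stays positive. Indeed, if initially $K(z)\geq E_p$, then the kicks have no effect and $I_b$ is constant, and otherwise $K(z)<E_p<E$ for all times. Composing the motions over $k$ revolutions of $\vartheta$ gives \eqref{run}.
\end{proof}

For smooth solutions we need the clock and the reservoir to be almost invisible. Put $m=1-(D+3)\rho$. We call $u\in\IS$ a \emph{$\delta$-extension} of $z\in S_m$ if $\pi_Nu=z$ and
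$$I_a+I_b=3\rho,\qquad I_{a+1}=\cdots=I_{a+D}=\rho,\qquad\omega I_b<2\delta.$$
All other modes of $u$ then vanish.

\begin{lemma}\label{invisible}
Let $\cA\subset\IP(\IH_\infty)$ be open, let $\Gamma\subset\cA$ be a compact set of unit vectors in $\IC^{2N+1}$, and fix $D$. If $\rho$ is small enough, then for every $b$ there are $\delta\in(0,1/2)$ and a neighborhood $\mathcal U$ of $\sqrt m\,\Gamma$ in $S_m$ such that all $\delta$-extensions of points of $\mathcal U$ lie in $\cA$.
\end{lemma}

\begin{proof}
The extensions of points of $\sqrt m\,\Gamma$ with $I_b=0$ form a compact set in a fixed finite-dimensional space. This set does not depend on $b$, and it approaches $S^1\cdot\Gamma$ as $\rho\to0$. For small $\rho$ it therefore lies in $\cA$, and so does a neighborhood of it.
\end{proof}

\section{Closing orbits and the small divisor problem}

We first prove a $C^\infty$-closing lemma.

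\begin{proposition}\label{closing}
Let $\cA\subset\IP(\IH_\infty)$ be open and non-empty. The finite-dimensional nonlinearities which have a periodic orbit that lies in a finite-dimensional projective space and meets $\cA$ are dense in $\FF$.
\end{proposition}

\begin{proof}
Fix $r$ and $F=F\circ\pi_N$, where $N$ is so large that $\cA$ contains a unit vector $z^*\in\IC^{2N+1}$. Let $d=4N+1$ be the dimension of the spheres $S_m$, and take $D=2d(r+1)+1$ and $\kappa=1/8$. We apply lemma \ref{invisible} to $\Gamma=\{z^*\}$ and choose $b$ with $\omega\rho\geq M+K(\sqrt m z^*)+2$. Put $E_0=K(\sqrt mz^*)+\delta/2$. We use the single window $(E_0,E_0+2\delta)$ with $J=\{E_0+\delta\}$.

The flow $\Phi_t=e^{ia^2t}\phi^K_t$ preserves $K$ and the surface measure of $S_m$. The ball of radius $\eps$ around $\sqrt mz^*$ has measure at least a constant times $\eps^d$. By the pigeonhole principle it contains a point $z_0$ which returns to it under $\Phi_T$ after $O(\eps^{-d})$ steps. Repeating this loop, we obtain a closed chain $z_0,z_1,\ldots,z_k=z_0$ of points on the $\Phi$-orbit of $z_0$ with
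$$|z_{l+1}-\Phi_T(z_l)|\leq2\eps,\qquad \eps^{-1}\leq k=O(\eps^{-d}).$$
The points $\Phi_{-lT/(k+1)}(z_l)$, $0\leq l\leq k$, followed by $z_0$, form a closed chain of length $k+1$ with jumps $O(\eps+1/k)=O(\eps)$. For large $Q$ we have $q\geq Q^D\geq k^2$, so $q$ is a sum of terms $k$ and $k+1$. By concatenation we get a closed chain $z_0,\ldots,z_q=z_0$ of length exactly $q$ with jumps $O(\eps)$.

All its points lie in $S_m\cap\{K\leq E_0-\delta/4\}$. Let $\chi\in C_c^\infty(\Omega_{E_0})$ be invariant and equal to one near this set. There are Hermitian matrices $A_l$, bounded independently of $Q$, with $\exp(-i\eps A_l)z_l=\Phi_{-T}(z_{l+1})$. The controls $h^l=\chi(z)\langle A_lz,z\rangle$ lie in a fixed set $\mathcal K$ as in section 6, and for large $Q$ they satisfy $\Psi_{h^l}(z_l)=e^{-ia^2T}z_{l+1}$.

Choose a cell $c$ and the program $\xi(c+l\alpha)=h^l$. Start at a $\delta$-extension $u$ of $z_0$ with $E=E_0+\delta$, with $\vartheta=0$ and with reading in the core of $c$. This state is admissible and lies in $\cA$. By proposition \ref{clock}, at time $qT$ the vector $z$ has become $e^{-ia^2qT}z_0$. The quantities $E$ and $K(z)$, and hence $I_b$ and $I_a$, have returned to their initial values. So have $\vartheta$ and all $\vartheta_l$, since $q\alpha_l\in\IZ$, while $\theta_a$ has increased by $a^2qT$. Thus $\phi^{F+W}_{qT}(u)=e^{-ia^2qT}u$. The orbit is non-constant because $\dot\vartheta\neq0$, and $\|W\|_r\leq C/Q$.
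\end{proof}

In infinite dimensions such an orbit cannot be continued directly by the implicit function theorem, because the multipliers of the high modes may accumulate at one. We deal with these small divisors by varying the period, as in a simple case of the scheme of \cite{CW}.

\begin{proposition}\label{persist}
Suppose that $F_0=F_0\circ\pi_N$ has a periodic orbit in $\CP^{2N}$ which meets the open set $\cA$. Then every neighborhood of $F_0$ contains a non-empty open set of nonlinearities which have a periodic orbit meeting $\cA$.
\end{proposition}

\begin{proof}
Let $T_0$ be the minimal period of the orbit, $\cE_0$ its energy, and $z^*\in\cA$ one of its points. Near $z^*$ we use symplectic flow box coordinates $(\tau,\cE,\zeta)$ on $\CP^{2N}$, in which $K=\cE$, $\dot\tau=1$ and $z^*=(0,\cE_0,0)$. Functions on $\CP^{2N}$ define elements of $\FF$ after homogeneous extension and a cut-off near the origin. We first make three arbitrarily small changes to $F_0$ which preserve the orbit.

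First, add a function supported in the box which, near the orbit, is a bump function of $\tau$ times a quadratic form in $\zeta$. This multiplies the linearized return map on the energy level by an arbitrary symplectic matrix near the identity. So we may assume that one is not an eigenvalue of this map. The orbit then belongs to a family parametrized by the energy.

Second, adding a small multiple of $(K-\cE_0)^2$ rescales time on the nearby energy levels. So we may assume that the period has non-zero derivative along the family. We use the period as the parameter and write
$$e^{i\mu_0(T)}\phi^K_T(z(T))=z(T).$$

Third, adding $\sigma|\pi_Nu|^2$ changes $\mu_0'$ by $\sigma$. So we may assume that, on a small compact interval $\mathcal J$ around $T_0$,
\begin{equation}\label{speed}
|j^2-\mu_0'(T)|\geq cj^2\quad\text{for all }|j|>N,\text{ with some }c>0 .
\end{equation}
We keep the notation $F_0$, $K$ and $(\tau,\cE,\zeta)$ for the modified system. Together with $|z|$ and a phase $\theta$, the functions $\tau,\cE,\zeta$ are local coordinates on $\IC^{2N+1}$.

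Now let $F$ be close to $F_0$. The unknowns are $\cE,\zeta,\mu$ and a small vector $w\in\ker\pi_N$. They determine $u=z+w\in\IS$, where $|z|^2=1-|w|^2$ and $\theta(z)=\tau(z)=0$. Write $e^{i\mu}\phi^F_T(u)=z'+w'$. By Duhamel's formula, $w'=w$ is equivalent to $d_jw_j=R_j$ for all $|j|>N$, where
$$d_j=e^{-i\mu}-e^{-iTj^2},\qquad R=-i\int_0^Te^{i(T-t)\Delta}(1-\pi_N)\nabla(F-F_0)(\phi^F_tu)\,dt .$$
Fix a smooth function $\chi$ which vanishes near $0$ and equals one on $[1,\infty)$. For $\kappa>0$ consider the modified system
\begin{equation}\label{modified}
\theta(z')=0,\qquad\tau(z')=0,\qquad\zeta(z')=\zeta,\qquad w_j=\chi\Big(\frac{j^2|d_j|}{\kappa}\Big)\frac{R_j}{d_j}.
\end{equation}
The factor multiplying $R_j$ grows at most polynomially in $j$, and so do its derivatives in $(T,\mu)$. On the other hand, for every $s$, the map $R$ is of class $C^1$ in $(T,u)$ with values in $\IH_s$, and it tends to zero in $C^1$ as $F\to F_0$. Hence \eqref{modified} is a system of class $C^1$ which converges in $C^1$ to the system for $F_0$.

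For $F=F_0$ the last equation is $w=0$. At $w=0$, the derivative of the first three equations in $(\cE,\zeta,\mu)$ is invertible along the family, by our first two changes, provided $\mathcal J$ is small. By the implicit function theorem, for fixed $\kappa$ and all $F$ in a neighborhood of $F_0$, the system \eqref{modified} has a solution $(u(T),\mu(T))$, $T\in\mathcal J$, which is $C^1$-close to $(z(T),\mu_0(T))$. By its last equation, $w$ is smooth and tends to zero in $\IH_\infty$ as $F\to F_0$. So we may assume that $u(T)$ lies in $\cA$ and is not stationary.

We may also assume that $\mu(T)$ satisfies \eqref{speed} with $c/2$ in place of $c$. The set of $T\in\mathcal J$ with $|d_j|<\kappa j^{-2}$ then consists of $O(j^2)$ intervals of length $O(\kappa j^{-4})$, with constants independent of $\kappa$. If $\kappa$ was chosen small enough, there is thus some $T\in\mathcal J$ with $|d_j|\geq\kappa j^{-2}$ for all $|j|>N$. For this $T$ the cut-off is inactive and $w'=w$.

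Conservation of the norm now gives $|z'|=|z|$, so $z'$ and $z$ can differ only in the coordinate $\cE$. The derivative of $H$ with respect to this coordinate is close to one, so conservation of energy gives $z'=z$. Hence $u(T)$ lies on a periodic orbit.
\end{proof}

\section{Completing the proof}

By Baire's theorem it suffices to show that each of the three properties holds on a residual subset of $\FF$. We fix a countable base of non-empty open sets for $\IP(\IH_\infty)$.

\begin{proof}[Proof of theorem \ref{main}, part i)]
Let $\cA$ belong to the base. By propositions \ref{closing} and \ref{persist}, the set of $F$ having a periodic orbit which meets $\cA$ contains an open dense set. Now take the intersection over all $\cA$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}, part ii)]
Call two open sets $\cA,\cB$ \emph{linked} for $F$ if there are $E_0\in\IR$ and a continuous path $\lambda:[0,3]\to\IS\cap\IH_\infty$ with
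$$\lambda([0,1])\subset\cA,\qquad\lambda([2,3])\subset\cB,\qquad H(\lambda(0)),H(\lambda(3))>E_0,\qquad H\circ\lambda<E_0\text{ on }[1,2].$$
Call them \emph{connected} for $F$ if $\phi^F_t(\cA)\cap\cB\neq\emptyset$ for some $t>0$. Both conditions are open in $F$.

\medskip
\noindent\emph{Claim: If $\cA,\cB$ are linked for $F$, then they are connected for some nonlinearities arbitrarily close to $F$.}
\medskip

By approximation we may assume that $F=F\circ\pi_N$ and that $\lambda$ lies in $\IC^{2N+1}$. Fix $r$, and take $D=2r+3$ and $\kappa=1/8$. Choose $\rho$ so small that lemma \ref{invisible} applies to $\lambda([0,1])\subset\cA$ and to $\lambda([2,3])\subset\cB$, and that the path $\sqrt m\lambda$ still satisfies the energy inequalities. Choose $b$ with $\omega\rho\geq M+E_0+1$. The lemma provides $\delta$ and neighborhoods $\mathcal U_\cA,\mathcal U_\cB$. We use the single window $(E_0,E_0+2\delta)$ with $J=\{E_0+\delta\}$.

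Let $\Omega^*$ be the component of $\Omega_{E_0}\cap S_m$ containing $\sqrt m\lambda([1,2])$, with its normalized surface measure. Follow the path in both directions until it first reaches the level $E_0$. This shows that the open sets
$$\cA'=\Omega^*\cap\mathcal U_\cA\cap\{K>E_0-\delta\},\qquad\cB'=\Omega^*\cap\mathcal U_\cB\cap\{K>E_0-\delta\}$$
are non-empty.

We apply lemma \ref{random} on $L^2(\Omega^*)$. The groups $V^j$ are given by composition with the flows of the basic controls $h^1,h^2,\ldots$, we set $h^0=0$, and $U$ is composition with $\phi^K_T$. Then
\begin{equation}\label{words}
P^kg=\frac1{(L+1)^k}\sum_{0\leq j_1,\ldots,j_k\leq L}g\circ\Psi_{h^{j_k}}\circ\cdots\circ\Psi_{h^{j_1}} .
\end{equation}
By lemma \ref{constant}, $\Pi$ is the projection onto the constants. Take $g=1_{\cB'}$, $f=1_{\cA'}$ and $\eta=|\cA'||\cB'|/2$. We find $k\leq C\eps^{-2}$ with $\langle P^kg,f\rangle>0$. So one of the compositions in \eqref{words} maps some $z\in\cA'$ into $\cB'$.

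For large $Q$ we have $k\leq CQ^{2r+2}<q$. Hence there is a program with values in $\{h^0,\ldots,h^L\}$ which assigns the controls of this composition to the cells $c,\ldots,c+(k-1)\alpha$. Start at a $\delta$-extension of $z$ with $E=E_0+\delta$, with $\vartheta=0$ and with reading in the core of $c$. By proposition \ref{clock}, this point of $\cA$ is mapped by $\phi^{F+W}_{kT}$ to a $\delta$-extension of a point of $\cB'$, which lies in $\cB$. This proves the claim.

\medskip
The set of $F$ for which $\cA,\cB$ are linked but not connected thus lies in the boundary of an open set, so it is nowhere dense. From now on let $F$ be in the residual set for which all linked pairs from the base are connected.

Let $G(u)\in\IH_\infty$ be the gradient of $H$ on the unit sphere. It is continuous in $u\in\IS\cap\IH_\infty$ and vanishes exactly at the stationary points. Suppose that $u\in\cA$ and $v\in\cB$ are joined by a path in $\Sigma_{E_0}$. Pushing this path a little along $-G$ lowers $H$ below $E_0$, and pushing its end points along $G$ raises $H$ above $E_0$. So $\cA$ and $\cB$ are linked.

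For $\cB$ in the base, let $\mathcal R_\cB$ be the open set of points whose forward orbit meets $\cB$. We have shown that every $u$ which can be joined to $\cB$ inside $\Sigma_{H(u)}$ lies in the closure of $\mathcal R_\cB$. The boundaries of the sets $\mathcal R_\cB$ are nowhere dense. So is the closed set of stationary points: otherwise $H$ would be constant on an open set, whereas its second derivative in the direction $\be_j$ is $2j^2+O(1)$. Outside these countably many nowhere dense sets, the forward orbit of $u$ is dense in its path component of $\Sigma_{H(u)}$.

It remains to see that this component is unbounded in $\IH_s$ for $s>1$. Consider the normalizations of the vectors
$$u+\delta j^{-1}\be_j+\sigma G(u),\qquad j\geq1 .$$
The function $H$ is smooth on $\IS\cap\IH_1$, its $\sigma$-derivative at $\delta=\sigma=0$ is positive, and the vectors $j^{-1}\be_j$ are bounded in $\IH_1$. The implicit function theorem gives $\delta_0>0$, independent of $j$, and uniformly bounded continuous functions $\sigma_j(\delta)$ on $[0,\delta_0]$ along which $H$ is constant and its $\sigma$-derivative stays positive. This defines paths in $\Sigma_{H(u)}$ starting at $u$. Since $u$ and $G(u)$ are smooth, their end points have $\IH_s$-norm at least a constant times $j^{s-1}$ for large $j$.
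\end{proof}

\begin{proof}[Proof of theorem \ref{main}, part iii)]
Let $\mathcal D$ be the countable set of polynomials in the functions $z_j\bar z_{j'}$ with coefficients in $\mathbb Q+i\mathbb Q$. These functions are bounded and generate the Borel sets of $\IP(\IH)$, so $\mathcal D$ is dense in $L^2(\mu_F)$ for every $F$. For $g\in\mathcal D$ the correlation
$$C_F(g,t)=\int(g\circ\phi^F_t)\,\bar g\,d\mu_F-\Big|\int g\,d\mu_F\Big|^2$$
is continuous in $F$ by proposition \ref{flow}. Hence the sets
$$\mathcal O(g,n)=\{F\in\FF:|C_F(g,t)|<1/n\text{ for some }t>0\}$$
are open. If $F$ lies in all of them, its flow is weakly mixing. Otherwise there would be an eigenfunction $f$ with mean zero and norm one. Then $|C_F(f,t)|=1$ for all $t$, and so $|C_F(g,t)|\geq1/2$ for all $t$ if $g\in\mathcal D$ is close to $f$.

To prove that $\mathcal O(g,n)$ is dense, fix a finite-dimensional $F$, an integer $r$ and $\eta>0$. After subtracting a constant and rescaling, we may assume that $F$ and $g$ are as in section 5. We make the following choices, in this order.
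\begin{itemize}
\item[1.] Take $D=2r+3$. Take $N$ and the windows from proposition \ref{equilibrium}.
\item[2.] Apply lemma \ref{random} to $g\in L^2(\nu)$, to $\eta$, and to the flows of the basic controls. This gives $L$ and $C$, which do not depend on $U$. Put $\mathcal K=\{h^0,\ldots,h^L\}$ with $h^0=0$.
\item[3.] Take $\kappa<\min(1/4,\eta/D)$. Take $\rho$ so small that $I_a,\ldots,I_{a+D}\geq2\rho$ with $\mu_F$-probability at least $1-\eta$.
\item[4.] Take $b$ so large that \eqref{large} holds, that $\int e^{-\omega I_a}d\mu_F\leq\eta$, and that $\|g\circ\phi^K_t-g\|_{L^2(\nu)}\leq\eta$ for $|t|\leq T$.
\end{itemize}
Below, the constants in $O(\eta)$ are absolute.

We determine the law of the relevant variables under $\mu_F$. We have $a^2I_a+b^2I_b=a^2(I_a+I_b)+\omega I_b$. So, conditioned on $z$, on $I_a+I_b$ and on the other modes, $\omega I_b$ is an exponential variable truncated at $\omega(I_a+I_b)$. By choice 4, the law of $(z,E)$ is within $\eta$ of $\nu$ in total variation. The variables $\vartheta$ and $y$ are uniformly distributed and independent of each other and of $(z,E)$. In particular the initial cell is uniformly distributed, and a state is admissible with probability $1-O(\eta)$.

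Let $Q$ be large, and let $U$ be composition with $\phi^K_T$. Lemma \ref{random} with $f=g$ and proposition \ref{equilibrium} give an integer $k\leq CQ^{2r+2}$ with
$$|\langle P^kg,g\rangle|\leq\eta+\|\Pi g\|\leq4\eta .$$
For a program $\xi$ and a cell $c$ put
$$A_c(\xi)=\big\langle g\circ\Psi_{\xi(c+(k-1)\alpha)}\circ\cdots\circ\Psi_{\xi(c)},\,g\big\rangle_{L^2(\nu)} .$$
We insert \eqref{run} for the admissible states. The other states contribute $O(\eta)$. All the maps in \eqref{run} preserve $\nu$, so by choice 4 the two factors $\phi^K_{\pm t_0}$ can be dropped at the cost of $2\eta$. This gives, for every program,
$$\int\big(g\circ\phi^{F+W}_{kT}\big)\,\bar g\,d\mu_F=\frac1q\sum_cA_c(\xi)+O(\eta).$$

Now choose the values of $\xi$ independently and uniformly from $h^0,\ldots,h^L$. For large $Q$ we have $k<q$, so each $A_c$ has mean $\langle P^kg,g\rangle$ by \eqref{words}. Moreover $|A_c|\leq1$, and $A_c$ and $A_{c'}$ are independent unless $c'=c+l\alpha$ with $|l|<k$. The variance of $q^{-1}\sum_cA_c$ is therefore at most $2k/q\leq2C/Q$. Hence some program satisfies
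$$\Big|\frac1q\sum_cA_c(\xi)\Big|\leq4\eta+(2C/Q)^{1/2}.$$
As $Q\to\infty$ we have $\|W\|_r\to0$, and so $d\mu_{F+W}/d\mu_F\to1$ uniformly. It follows that $|C_{F+W}(g,kT)|=O(\eta)$ for all large $Q$. Since $r$ and $\eta$ were arbitrary, $\mathcal O(g,n)$ is dense.
\end{proof}

\end{document}
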